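\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\renewcommand{\theenumi}{\alph{enumi}}
\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SB}{SB}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ot}{\otimes}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Noether's problem for spin groups]{Noether's problem for spin groups in characteristic 2}
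\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Noether's problem asks whether the field of invariants of a generically free representation of an algebraic group is stably rational. For the split group $\Spin_n$ in characteristic different from 2, the answer is known to be yes for $n \le 14$ and has been conjectured to be no for large $n$. We prove that over every field of characteristic 2 the answer is yes for all $n$. More precisely, the field of invariants of $n$ vectors and one (half-)spinor is purely transcendental.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $G$ be an algebraic group over a field $k$ and $V$ a generically free representation of $G$. Up to adjoining indeterminates, the field $k(V)^G$ depends only on $G$. Noether's problem asks whether this field is stably rational over $k$, or in other words whether the classifying space $BG$ is; see \cite{CTS} for a survey. The answer is easily seen to be yes for $\SL_n$, $\Sp_{2n}$ and $\SO_n$.

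The spin groups are much harder. Their study goes back to Bogomolov \cite{Bog} and Kordonskii \cite{Kord}. Reichstein and Scavia \cite{RS} proved that $B\Spin_n$ is stably rational for $n \le 14$ when $\car k \ne 2$. That range is special because of the small size of the spin representations and the resulting classification of spinors. Beyond it, the essential dimension of $\Spin_n$ grows exponentially, in characteristic 2 as well as in other characteristics \cite{BRV, GG, Totaro}. Merkurjev conjectured that for $\car k \ne 2$ and large $n$ the space $B\Spin_n$ is not even retract rational, see \cite{Mer17, Mer19}. We know of no earlier result, in any characteristic, that gives a positive answer for infinitely many $n$.

\subsection{}
Here we settle the problem in characteristic 2. Write $W$ for the vector representation of $\Spin_n$ and $S$ for the spin representation ($n$ odd) or a half-spin representation ($n$ even). Theorem \ref{main} says that \emph{over every field $k$ of characteristic 2 and for every $n \ge 3$, the field}
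\[
k(W^{\oplus n} \oplus S)^{\Spin_n}
\]
\emph{is purely transcendental over $k$.} In particular $B\Spin_n$ is stably rational for all $n$, and the analogue of Merkurjev's conjecture in characteristic 2 is false.

The proof has two steps. One of them identifies the field of invariants, up to indeterminates, with the function field of the Severi--Brauer variety of a tensor product of generic quaternion algebras $[a_i, b_i)$. The other, Proposition \ref{chart}, gives equations for a dense open subset of that variety. They are built from the Frobenius map, and each has the shape
\[
a_i = \text{a polynomial not involving } a_1, a_2, \ldots.
\]
The variety has no rational point over $k(a,b)$, but these equations show that its function field is rational over the smaller field $k$.

The same equations parametrize all quadratic forms of a given dimension with trivial Arf and Clifford invariants. We record this in Section \ref{forms.sec}.

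\subsection{}
Both steps have precedents. Passing from spin groups to the generic splitting of a Clifford algebra is standard, cf.~\cite{BRV, Mer19}. Describing $p$-algebras by derivations of a purely inseparable splitting field goes back to Jacobson and Hochschild \cite{Hoch}, see also \cite[Ch.~9]{GS}. Proposition \ref{chart} is a scheme-theoretic form of that description, and for a single symbol it is closely related to Oesterl\'e's equation \cite[Ch.~VI]{Oest} for the group $R_{K/F}(\Gm)/\Gm$ with $K/F$ inseparable of degree $p$. What we add is the observation that the equations can be solved for the parameters of the algebra, and the consequence for Noether's problem.

The method says nothing about characteristic different from 2, where Merkurjev's conjecture was made.

\section{Background: Invariant fields and Clifford algebras}

\subsection{Notation}
Algebraic groups are smooth affine group schemes of finite type over a field, and torsors are taken in the fppf topology. A field extension is \emph{rational} if it is finitely generated and purely transcendental. It is \emph{stably rational} if it becomes rational after adjoining finitely many indeterminates. For quadratic forms we follow \cite{EKM}, and in characteristic 2 we use the following notation.
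\begin{itemize}
\item $[1,a]$: the quadratic form $x^2 + xy + ay^2$.
\item $\langle c \rangle$: the quadratic form $cz^2$.
\item $[a,b)$: the quaternion algebra generated by $\partial, t$ with $\partial^2 + \partial = a$, $t^2 = b \ne 0$ and $\partial t + t \partial = t$.
\item $C(q)$, $C_0(q)$: the Clifford algebra and the even Clifford algebra of $q$.
\item $d(q)$: the half-discriminant of a form $q$ in an odd number of variables.
\end{itemize}
A form of even dimension is \emph{nondegenerate} if its polar form is, and a form $q$ of odd dimension is nondegenerate if $d(q) \ne 0$.

\subsection{Generically free representations}
A representation $V$ of an algebraic group $G$ over $k$ is \emph{generically free} if some dense open $G$-stable subscheme $U$ is the total space of a $G$-torsor $U \to U/G$ over a variety. In that case $k(V)^G$ is the function field of $U/G$. We recall the well-known ``no-name lemma''.

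\begin{lem} \label{noname}
If $V$ is generically free and $V'$ is any representation, then $V \oplus V'$ is generically free and $k(V \oplus V')^G$ is rational over $k(V)^G$ of transcendence degree $\dim V'$.
\end{lem}

\begin{proof}
By descent, $(U \times V')/G$ is a vector bundle over $U/G$.
\end{proof}

\subsection{Clifford algebras} \label{cliff}
Let $F$ be a field of characteristic 2. We need the following standard facts, for which see \cite[Ch.~II and \S98]{EKM} or \cite[\S8]{KMRT}.

The Brauer class of $[a,b)$ is additive in $a$, is multiplicative in $b$, and is trivial if $a = u^2 + u$ for some $u \in F$. The isometry class of $[1,a]$ is unchanged by adding $u^2 + u$ to $a$.

Every nondegenerate form of even dimension is an orthogonal sum $q$ of forms $b_i[1,a_i]$, and then
\begin{equation} \label{C.eq}
C(q) \cong \bigotimes\nolimits_i [a_i, b_i)
\quad \text{and} \quad
C_0(q \perp \langle c \rangle) \cong \bigotimes\nolimits_i [a_i, cb_i) \quad \text{for $c \in F^\times$.}
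\end{equation}
The center of $C_0(q)$ is $F[\delta]/(\delta^2 + \delta + \sum a_i)$. The Arf invariant of $q$ is trivial when this center is $F \times F$. In that case $C_0(q)$ is a product of two central simple algebras of degree $2^{(\dim q)/2 - 1}$, both Brauer equivalent to $C(q)$. Their common class is the Clifford invariant of $q$, and it does not change when $q$ is scaled.

\subsection{Spin groups} \label{spin}
Let $\car k = 2$ and let $q_0$ be a nondegenerate quadratic form on a $k$-vector space $W$ of dimension $n \ge 3$. The group $\SO(q_0)$ is the kernel of the Dickson invariant $\Orth(q_0) \to \Z/2$ if $n$ is even, and of the determinant $\Orth(q_0) \to \mu_2$ if $n$ is odd. Here $\Orth(q_0)$ is the orthogonal group scheme, and the Dickson invariant records its action on the center of $C_0(q_0)$. There is an exact sequence
\[
1 \to \mu_2 \to \Spin(q_0) \to \SO(q_0) \to 1.
\]
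The group $\Spin(q_0)$ lies in the unit group of $C_0(q_0)$, with $\mu_2$ consisting of scalars, and conjugation induces the natural action of $\SO(q_0)$ on $C_0(q_0)$. Every nondegenerate form of rank $n$ over a $k$-scheme is fppf locally isometric to $q_0$. For all of this, see \cite[App.~C]{Conrad} and \cite[\S23]{KMRT}.

Put $m := \lfloor (n-1)/2 \rfloor$. \emph{We assume throughout that $C_0(q_0)$ is split}, meaning that
\[
C_0(q_0) \cong \begin{cases}
\End(S) & \text{if $n$ is odd;} \\
\End(S) \times \End(S') & \text{if $n$ is even,}
\end{cases}
\]
for vector spaces $S, S'$ of dimension $2^m$. Then $S$ is a representation of $\Spin(q_0)$ on which $\mu_2$ acts faithfully by scalars. The assumption holds when $q_0$ has maximal Witt index, in which case $\Spin(q_0)$ is the split group $\Spin_n$.

\section{Severi--Brauer varieties of products of symbols}

\subsection{} \label{sb}
Let $A$ be a central simple algebra of degree $e$ over a field $F$. Its \emph{Severi--Brauer variety} $\SB(A)$ has as $R$-points, for a commutative $F$-algebra $R$, the left ideals $J$ of $A_R := A \ot R$ such that $A_R/J$ is locally free of rank $e$ over $R$. For $A = \End(M)$, sending a line to its annihilator identifies the projective space $\PP(M)$ of lines in $M$ with $\SB(A)$. In particular $\SB(A)$ is always geometrically integral.

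\subsection{An affine chart} \label{chart.sec}
In this section $F$ has characteristic $p > 0$; later only $p = 2$ is used. Given $a_1, \ldots, a_m \in F$ and $b_1, \ldots, b_m \in F^\times$, let $A(a,b)$ be the $F$-algebra with generators $t_i, \partial_i$ for $1 \le i \le m$ and relations
\begin{equation} \label{rel}
[t_i, t_j] = [\partial_i, \partial_j] = 0, \quad [\partial_i, t_j] = \delta_{ij} t_j, \quad t_i^p = b_i, \quad \partial_i^p - \partial_i = a_i.
\end{equation}
It is a tensor product of $m$ cyclic algebras of degree $p$, so it is central simple of degree $p^m$. For $p = 2$ it is $\bigotimes_i [a_i, b_i)$.

Let $I = (I_1, \ldots, I_m)$ range over $\{0, \ldots, p-1\}^m$, and write $t^I := \prod t_i^{I_i}$ and $b^I := \prod b_i^{I_i}$. In the affine space over $F$ with coordinates $u_1, \ldots, u_m$ and $x_I$ for $I \ne 0$, let $X(a,b)$ be the closed subscheme defined by
\begin{equation} \label{X.eq}
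a_i = u_i^p - u_i + \sum_{I \ne 0} I_i \, x_I^p \, b^I \quad \text{for $1 \le i \le m$.}
\end{equation}

\begin{prop} \label{chart}
The scheme $X(a,b)$ is isomorphic to a dense open subscheme of $\SB(A(a,b))$.
\end{prop}

\begin{proof}
Put $A := A(a,b)$ and let $K$ be the commutative subalgebra generated by the $t_i$. The $p^m$ monomials $t^I$ form a basis of $K$. Let $X' \subseteq \SB(A)$ be the subfunctor of those $J$ for which $K_R \to A_R/J$ is bijective. This is a map between locally free modules of the same rank, so $X'$ is an open subscheme.

An ideal $J \in X'(R)$ makes $K_R$ into a left $A_R$-module in which $K_R$ acts by multiplication. Conversely, such a module structure determines an element of $X'(R)$, namely the annihilator of $1$. These constructions are mutually inverse. Hence $X'(R)$ is the set of $m$-tuples of $R$-linear operators $\partial_i$ on $K_R$ that satisfy \eqref{rel}.

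Let $D_i$ be the $R$-derivation of $K_R$ with $D_i(t^I) = I_i t^I$. The $D_i$ commute with one another, and $D_i^p = D_i$. The relations $[\partial_i, t_j] = \delta_{ij} t_j$ say that $\partial_i - D_i$ is $K_R$-linear, that is,
\[
\partial_i = D_i + f_i \quad \text{for some $f_i = \sum\nolimits_I f_{i,I}\, t^I \in K_R$.}
\]
The relations $[\partial_i, \partial_j] = 0$ then become $D_i(f_j) = D_j(f_i)$, that is, $I_i f_{j,I} = I_j f_{i,I}$ for all $I$. This is no condition for $I = 0$. For $I \ne 0$ some $I_j$ is invertible in $R$, and the condition says that $(f_{1,I}, \ldots, f_{m,I}) = x_I \cdot I$ for a unique $x_I \in R$. So the $\partial_i$ commute if and only if
\[
f_i = u_i + \sum_{I \ne 0} I_i \, x_I \, t^I \quad \text{for all $i$,}
\]
with uniquely determined $u_i, x_I \in R$.

It remains to impose $\partial_i^p - \partial_i = a_i$. For a derivation $D$ and an element $f$ of a commutative ring of characteristic $p$, Jacobson's formula gives the equality of operators
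\[
(D + f)^p = D^p + f^p + D^{p-1}(f).
\]
(For $p = 2$ this is immediate from $Df + fD = D(f)$.) Since $I_i^p = I_i$ in $R$, we have $D_i^{p-1}(f_i) = f_i - u_i$, and therefore
\[
\partial_i^p - \partial_i = f_i^p - u_i = u_i^p - u_i + \sum_{I \ne 0} I_i \, x_I^p \, b^I.
\]
Thus $X'(R) = X(a,b)(R)$, functorially in $R$.

Finally, \eqref{X.eq} has a solution over an algebraic closure of $F$ with all $x_I = 0$. So $X'$ is nonempty, hence dense.
\end{proof}

\begin{eg}
For $p = 2$ and $m = 1$, the proposition recovers the familiar affine equation $u^2 + u + bx^2 = a$ for the conic of $[a,b)$.
\end{eg}

\subsection{Generic symbols}
We now treat the $a_i$ and $b_i$ as variables.

\begin{cor} \label{generic}
Let $\car k = p$ and let $F = k(a_1, \ldots, a_m, b_1, \ldots, b_m, y_1, \ldots, y_s)$, where the listed elements are algebraically independent over $k$ and $s \ge 0$. Then the function field of $\SB(A(a,b))$ is rational over $k$.
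\end{cor}

\begin{proof}
By Proposition \ref{chart}, the function field is the fraction field of the coordinate ring of $X(a,b)$. That ring is a nonzero localization of the quotient of the polynomial ring $k[a,b,y,u,x]$ by the equations \eqref{X.eq}. These equations eliminate the $a_i$, so the quotient is the polynomial ring $k[b,y,u,x]$. Hence the function field is $k(b,y,u,x)$.
\end{proof}

\section{The generic quadratic form}

From now on $\car k = 2$, and $W$, $q_0$, $S$, $n$, $m$ are as in Section \ref{spin}.

\subsection{Splitting off planes}
Let $Q$ be the variety of nondegenerate quadratic forms on $k^n$, an open subset of an affine space. Write $q$ for the form over $k(Q)$ given by the generic point.

\begin{lem} \label{GS.lem}
There is a set of algebraically independent generators of $k(Q)$ over $k$ that contains elements $a_i, b_i, \gamma_i$, and also an element $c$ if $n$ is odd, such that:
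\begin{enumerate}
\item if $n = 2m+2$, then $q \cong b_0[1,a_0] \perp b_1[1,a_1] \perp \cdots \perp b_m[1,a_m]$;
\item if $n = 2m+1$, then $q \cong b_1[1,a_1] \perp \cdots \perp b_m[1,a_m] \perp \langle c \rangle$ and $d(q) = c \prod \gamma_i^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Call the first two variables $x, y$ and write
\[
q = q'(x,y) + x \ell_1 + y \ell_2 + q'' \quad \text{with} \quad q'(x,y) = \alpha x^2 + \gamma xy + \beta y^2,
\]
where $\ell_1, \ell_2$ are linear forms and $q''$ is a quadratic form in the remaining variables. Then
\[
q = q'(x + \ell_2/\gamma,\ y + \ell_1/\gamma) + \tilde q \quad \text{for} \quad \tilde q := q'' + q'(\ell_2, \ell_1)/\gamma^2.
\]
The coefficients of $q'$, $\ell_1$, $\ell_2$ and $\tilde q$ are again algebraically independent generators of $k(Q)$.

Repeat this with $\tilde q$. After a change of variables of determinant 1, the form $q$ becomes an orthogonal sum of forms $\alpha_i x^2 + \gamma_i xy + \beta_i y^2$, together with a form $\langle c \rangle$ if $n$ is odd. All of these coefficients belong to one set of algebraically independent generators. For odd $n$, the half-discriminant of the sum is $c \prod \gamma_i^2$.

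Now put $b_i := \alpha_i$ and $a_i := \alpha_i \beta_i / \gamma_i^2$. The $i$-th binary form is isometric to $b_i[1,a_i]$, and $k(\alpha_i, \beta_i, \gamma_i) = k(a_i, b_i, \gamma_i)$.
\end{proof}

\subsection{Its Clifford algebra} \label{frames}
Let $U_0 \subset W^{\oplus n}$ be the open set of bases of $W$, which we view as isomorphisms $g \colon k^n \to W$. The map $g \mapsto q_0 \circ g$ makes $U_0$ an $\Orth(q_0)$-torsor over $Q$, whose fiber over a form consists of the isometries from that form to $q_0$. It factors as
\[
U_0 \to Y \to Q,
\]
where the first map is an $\SO(q_0)$-torsor and the second is a torsor under $\Z/2$ or $\mu_2$. As $U_0$ is integral, so is $Y$.

Twisting $\End(S)$ by $U_0 \to Y$ gives an Azumaya algebra on $Y$ of degree $2^m$. Write $A$ for its fiber over the function field $F := k(Y)$. The corresponding twist of $C_0(q_0)$ has generic fiber $C_0(q_F)$. So $A$ is $C_0(q_F)$ if $n$ is odd, and is one of the two factors of $C_0(q_F)$ if $n$ is even.

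\begin{prop} \label{A.prop}
There is a set of algebraically independent generators of $F$ over $k$ containing elements $a_1, \ldots, a_m, b'_1, \ldots, b'_m$ such that $A \cong \bigotimes_{i=1}^m [a_i, b'_i)$.
\end{prop}

\begin{proof}
Take the generators of $k(Q)$ provided by Lemma \ref{GS.lem}.

Suppose $n$ is even. By the description of the Dickson invariant, $Y$ parametrizes forms together with an isomorphism from the center of the even Clifford algebra to $k \times k$. Hence
\[
F = k(Q)(\delta) \quad \text{with} \quad \delta^2 + \delta = a_0 + a_1 + \cdots + a_m.
\]
Replace $a_0$ by $\delta$, and replace $b_i$ by $b'_i := b_0 b_i$ for $1 \le i \le m$. The new elements generate $F$, and their number is the transcendence degree of $F$, so they are algebraically independent. In the Brauer group of $F$ we have $[a_0, b_0) = \sum_{i=1}^m [a_i, b_0)$. By Section \ref{cliff}, the class of $A$ is therefore
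\[
\sum_{i=0}^m [a_i, b_i) = \sum_{i=1}^m [a_i, b'_i).
\]
Both $A$ and $\bigotimes_{i=1}^m [a_i, b'_i)$ have degree $2^m$, so they are isomorphic.

Suppose $n$ is odd. Fix a basis of $W$ and put $\delta := \det g$, so that $d(q_0 \circ g) = \delta^2 d(q_0)$. The function $\delta$ descends to $Y$. It gives a $\mu_2$-equivariant map from $Y$ to the $\mu_2$-torsor over $Q$ of square roots of $d/d(q_0)$, and such a map is an isomorphism. Hence
\[
F = k(Q)(\delta) \quad \text{with} \quad d(q_0)\, \delta^2 = c \prod \gamma_i^2.
\]
Replace $c$ by $\delta$, and replace $b_i$ by $b'_i := cb_i$. As before we obtain algebraically independent generators of $F$, and \eqref{C.eq} gives the claim about $A$.
\end{proof}

\section{Invariants of vectors and a spinor}

\subsection{}
We can now prove the main result.

\begin{theorem} \label{main}
Let $k$ be a field of characteristic 2 and let $(W, q_0)$ be a nondegenerate quadratic space over $k$ of dimension $n \ge 3$ with split even Clifford algebra. Let $G := \Spin(q_0)$, for example $G = \Spin_n$, and let $S$ be the spin representation or a half-spin representation. Then $W^{\oplus n} \oplus S$ is generically free, and
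\[
k(W^{\oplus n} \oplus S)^G
\]
is rational over $k$.
\end{theorem}

\begin{proof}
We keep the notation of Section \ref{frames}. The group $\SO(q_0)$ acts on $\PP(S) = \SB(\End(S))$, and
\[
Z := (U_0 \times \PP(S))/\SO(q_0)
\]
is the Severi--Brauer scheme of the twist of $\End(S)$ over $Y$. The generic fiber of $Z \to Y$ is $\SB(A)$. By Proposition \ref{A.prop} and Corollary \ref{generic}, the field $k(Z)$ is rational over $k$.

Let $U := U_0 \times (S \setminus \{0\})$, a dense open subset of $W^{\oplus n} \oplus S$, and let $\Gm$ act on $U$ by scaling $S$. This commutes with the action of $G$. The diagonal copy of $\mu_2$ in $G \times \Gm$ acts trivially, so the group $\Gamma := (G \times \Gm)/\mu_2$ acts on $U$. It fits into exact sequences
\[
1 \to \Gm \to \Gamma \to \SO(q_0) \to 1
\quad \text{and} \quad
1 \to G \to \Gamma \to \Gm \to 1.
\]
The map $U \to U_0 \times \PP(S)$ is a $\Gm$-torsor, and $U_0 \times \PP(S) \to Z$ is an $\SO(q_0)$-torsor. By the first sequence, $U \to Z$ is a $\Gamma$-torsor. By the second, it factors as a $G$-torsor $U \to U/G$ followed by a $\Gm$-torsor $U/G \to Z$. In particular the representation is generically free.

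By Hilbert's Theorem 90, the torsor $U/G \to Z$ is trivial at the generic point. So $k(U/G)$ is obtained from $k(Z)$ by adjoining one indeterminate, and it is rational over $k$.
\end{proof}

\subsection{Other representations}
The no-name lemma carries the conclusion over to every generically free representation.

\begin{cor} \label{noether}
Let $k$ and $G$ be as in Theorem \ref{main} and let $V$ be a generically free representation of $G$.
\begin{enumerate}
\item \label{noether.all} The field $k(V)^G$ becomes rational over $k$ after adjoining $n^2 + 2^m$ indeterminates. In particular, $B\Spin_n$ is stably rational for every $n \ge 3$.
\item \label{noether.S} If $S$ is a direct summand of $V$, then $n^2$ indeterminates suffice.
\end{enumerate}
\end{cor}

\begin{proof}
Put $V_0 := W^{\oplus n} \oplus S$. By Lemma \ref{noname}, the field $k(V \oplus V_0)^G$ is rational both over $k(V)^G$ and over $k(V_0)^G$, which gives \eqref{noether.all}. For \eqref{noether.S}, argue in the same way with $V \oplus W^{\oplus n}$, which has both $V$ and $V_0$ as direct summands.
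\end{proof}

\begin{eg}
For $n > 14$ not divisible by 4, the representation $S$ of $\Spin_n$ is generically free in every characteristic \cite[Th.~1.1]{GG}. If also $2^m \ge n^2$, as is the case for $n \ge 19$, then Lemma \ref{noname} and Corollary \ref{noether}\eqref{noether.S} show that the field $k(S \oplus S)^{\Spin_n}$ of invariants of two spinors is rational. We do not know whether $k(S)^{\Spin_n}$ itself is rational.
\end{eg}

\section{Quadratic forms with trivial Arf and Clifford invariants} \label{forms.sec}

\subsection{A parametrization}
In this section $F$ is any field of characteristic 2, and we regard the indices $I \ne 0$ of Section \ref{chart.sec} as nonempty subsets of $\{1, \ldots, m\}$. The following statement expresses Theorem \ref{main} concretely in terms of quadratic forms. It concerns only rational points, and at that level the splitting criterion behind it is part of Hochschild's theory \cite{Hoch}.

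\begin{prop} \label{param}
A nondegenerate quadratic form over $F$ of dimension $2m+2$ has trivial Arf and Clifford invariants if and only if it is isometric to
\[
c \cdot \bigl( [1, a_1 + \cdots + a_m] \perp b_1[1,a_1] \perp \cdots \perp b_m[1,a_m] \bigr),
\quad \text{where} \quad a_i = \sum_{I \ni i} x_I^2 \, b^I,
\]
for some $c, b_1, \ldots, b_m \in F^\times$ and $x_I \in F$.
\end{prop}

\begin{proof}
By Section \ref{cliff}, the forms with trivial Arf invariant are those of the displayed shape with arbitrary $a_i \in F$, and the Clifford invariant of such a form is the class of $A(a,b)$. If the $a_i$ are as in the statement, then $X(a,b)$ has an $F$-point with $u = 0$. So $A(a,b)$ is split by Proposition \ref{chart}.

Conversely, suppose $A(a,b)$ is split. If $F$ is infinite, then $X(a,b)$ has an $F$-point because it is a dense open subset of a projective space. If $F$ is finite, then it is perfect, and we solve \eqref{X.eq} by taking $x_{\{i\}} = \sqrt{a_i/b_i}$ and all other coordinates zero. In either case we may subtract $u_i^2 + u_i$ from $a_i$ without changing the isometry class of the form.
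\end{proof}

\begin{remark}
The family has $2^m + m$ parameters, all of them free. For comparison, when $n = 2m+2 \ge 18$ and $n \equiv 2 \bmod 4$, the essential dimension of $\Spin_n$ over an algebraically closed field of characteristic 2 is $2^m - n(n-1)/2$ by \cite{Totaro}.
\end{remark}

\subsection{Sums of Pfister forms}
The parametrization also gives an explicit decomposition in the Witt group.

\begin{cor}
A nondegenerate quadratic form over $F$ of dimension $2m+2 \ge 4$ with trivial Arf and Clifford invariants is Witt equivalent to a scalar multiple of a sum of at most $(m-4)2^{m-1} + m + 2$ quadratic 3-fold Pfister forms.
\end{cor}

\begin{proof}
Write $\pf{b}$ for the diagonal bilinear form with entries $1, b$, and put $\pf{b,b'} := \pf{b} \ot \pf{b'}$. The Witt class of $[1,a]$ is additive in $a$. So, up to the scalar $c$, the form in Proposition \ref{param} is Witt equivalent to
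\[
\sum_i \pf{b_i} \ot [1,a_i] = \sum_I \Bigl( \sum_{i \in I} \pf{b_i} \Bigr) \ot [1, x_I^2 b^I].
\]
Fix $I = \{i_1, \ldots, i_s\}$ and put $\beta_j := b_{i_1} \cdots b_{i_j}$. From the identity $\pf{b} + \pf{b'} = \pf{bb'} + \pf{b,b'}$ in the Witt ring we get
\[
\sum_{i \in I} \pf{b_i} = \pf{\beta_s} + \sum_{j=2}^s \pf{\beta_{j-1}, b_{i_j}}.
\]
The Pfister form $\pf{\beta_s} \ot [1, x_I^2 \beta_s]$ is isotropic, hence hyperbolic. If $s \ge 2$, it is a subform of the Pfister form contributed by $j = s$, which is therefore hyperbolic too. So $I$ contributes at most $\max(s-2, 0)$ Pfister forms, and summing over $I$ gives the stated bound.
\end{proof}

\begin{eg}
The bound is 0 for $m \le 2$ and is 1 for $m = 3$. We recover the classical facts that such a form is hyperbolic in dimension at most 6, and is similar to a Pfister form in dimension 8.
\end{eg}

\end{document}
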